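\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{propo}{Proposition}[section]
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\proof}{\noindent{\it Proof.}\ }
\newcommand{\cqfd}{\hfill$\Box$\medskip}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\ns}[1]{\|#1\|_\star}
\newcommand{\vs}{{\bf s}}
\newcommand{\vj}{{\bf j}}
\newcommand{\vS}{{\bf S}}
\newcommand{\vb}{{\bf b}}
\newcommand{\vp}{{\bf p}}
\newcommand{\va}{{\bf a}}
\newcommand{\vk}{{\bf k}}
\newcommand{\vY}{{\bf Y}}

\begin{document}

\begin{center}
{\Large Absence of Ballistic Transport\\[2mm] in the Heisenberg and Hubbard Chains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 1 truecm

We prove that the spin Drude weight of the spin-$\frac12$ XXZ chain vanishes in zero field, for every anisotropy $|\Delta|\ge1$ and every non-zero temperature. We prove the same for the Hubbard chain at any non-zero coupling, and show that its charge Drude weight vanishes at half filling. Such ideal insulating behaviour was conjectured in the 1990s. It has been supported by numerics and by Bethe ansatz arguments that assume the string hypothesis. Our proof does not use the Bethe ansatz and is quantitative: the mean square displacement is $O(t^{8/5+\epsilon})$ for $|\Delta|>1$, and $O(t^2/\log t)$ in the other cases. We attach to each segment of the chain a non-local charge, of quantum-group or Yangian type, whose time derivative only involves the two ends of the segment. From it we build a finitely-supported operator whose time derivative is the current, up to a small remainder.

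\newpage

\section{Introduction}

A quantum chain is an ideal conductor if part of a current set up in it never decays. This is common in integrable chains, because the current may overlap with one of their many conserved quantities. It is much harder to show that a given chain is {\em not} an ideal conductor, since all conserved quantities must then be excluded, including those that nobody has found.

Let $\omega$ be the Gibbs state of the infinite chain, $\tau_t$ the time evolution, and $j_x$ the current through the bond $(x,x+1)$. In all cases considered here $\omega(j_x)=0$. The charge transferred through this bond in a time $t$ is
\beq\label{Q}
 Q_x(t)=\int_0^t du\,\tau_u(j_x).
\eeq
The mean square displacement of the charge and, up to normalisation, the Drude weight are
\beq\label{drude}
 \sigma^2(t)=\sum_x\omega\big(Q_x(t)\,Q_0(t)\big),\qquad
 {\sf D}=\lim_{t\to\infty}\frac{\sigma^2(t)}{t^2}.
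\eeq
Transport is ballistic when ${\sf D}>0$.

Zotos and Prelov\v sek \cite{ZP}, following \cite{CZP}, proposed that an integrable chain can be an ideal insulator, with ${\sf D}=0$ at all temperatures. The standard candidates are the XXZ chain with $|\Delta|\ge1$ in zero field and the half-filled Hubbard chain. The question is reviewed in \cite{Review}.

A large literature is devoted to it. Bethe ansatz calculations gave ${\sf D}=0$ for $|\Delta|\ge 1$ \cite{Zotos,Peres}, while other such calculations gave ${\sf D}>0$ at $\Delta=1$ \cite{Benz} and for the half-filled Hubbard chain \cite{FK}. The closest works to ours are the upper bounds of Carmelo, Prosen and collaborators \cite{CPC,CNP} and the hydrodynamic analysis of Ilievski and De Nardis \cite{IDN}. They find ${\sf D}=0$, but rest on the string description of Bethe states or on the completeness of a known family of charges. The rigorous results go in the opposite direction. Mazur's inequality gives ${\sf D}>0$ at non-zero magnetisation \cite{ZNP}. Quasi-local charges give ${\sf D}>0$ at high temperature in zero field for a dense set of $|\Delta|<1$ \cite{Prosen,IP}. Quadratic charges give lower bounds on diffusion constants \cite{Prosen14,Doyon}. We know of no earlier proof of an upper bound $\sigma^2(t)=o(t^2)$ in these models, at any finite anisotropy or coupling, even at infinite temperature.

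Our purpose is to supply such bounds. For every finite inverse temperature $\beta$, zero included, every $\epsilon>0$ and all $t\ge2$, we show the following.
\begin{itemize}
\item For the XXZ chain in zero field with $|\Delta|>1$,
\beq\label{main1}
 \sigma^2(t)\le C\,t^{8/5+\epsilon},\qquad \omega\big(Q_0(t)^2\big)\le C\,t^{4/5+\epsilon}.
\eeq
\item For the XXZ chain in zero field with $|\Delta|=1$,
\beq\label{main2}
 \sigma^2(t)\le C\,\frac{t^2}{\log t}.
\eeq
\item For the Hubbard chain with $U\ne0$, the bound (\ref{main2}) holds for the spin current in zero field at any chemical potential. It also holds for the charge current at half filling in any field.
\end{itemize}
In all these cases ${\sf D}=0$. By \cite{Prosen}, the threshold $|\Delta|=1$ cannot be lowered. The rates are not expected to be optimal: the predicted growth of $\sigma^2$ is $t$ in the first case and $t^{4/3}$ in the others \cite{GV,Review}.

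The method starts from an observation of Bernard and Doyon \cite{BD} on full counting statistics. The charge of a reservoir is not a local operator, but its variation in time is generated at the contact, so that transport can be expressed through finitely-supported operators. They apply this to the electric charge. We apply it to the hidden charges of a long segment: its total spin under the quantum group $U_q(sl_2)$ \cite{PS}, and its first Yangian charge \cite{Luscher,Bernard,UK}. The ordinary charge of a segment changes by the {\em difference} of the currents at its two ends. Suitable functions of the hidden charges change by their {\em sum}, up to a remainder. The total current is therefore almost a time derivative.

Bounding transport by writing a current as a time derivative plus a remainder is a known device, used for instance near localised limits in \cite{DRH}. The symmetries are known as well. What is new is the choice of operators and the control of the remainder without a small parameter.

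Section \ref{smodel} presents the chains and the properties of their Gibbs states that we use. Section \ref{seasy} proves (\ref{main1}), and Section \ref{sflat} proves (\ref{main2}). Three computations are left to the appendices.

\section{The chains and their stationary states}\label{smodel}

\subsection{General discussion: models and Gibbs states}

The Hamiltonians are formal sums $H=\sum_xh_x$, with $h_x$ acting on the sites $x$ and $x+1$. We write $\dot A=i[H,A]$, and $A_x$ for the translate of $A$ by $x$. Each site carries a spin $\vs_x=(s_x^{(1)},s_x^{(2)},s_x^{(3)})$. We abbreviate $s_x=s_x^{(3)}$ and $s^\pm_x=s_x^{(1)}\pm is_x^{(2)}$. The spin current is
\beq\label{current}
 j_x=i[h_x,s_{x+1}]=-i[h_x,s_x],\qquad \dot s_x=j_{x-1}-j_x .
\eeq

The XXZ chain has spins $\frac12$ and
\beq\label{xxz}
 h_x=s_x^{(1)}s_{x+1}^{(1)}+s_x^{(2)}s_{x+1}^{(2)}+\Delta\,s_x^{(3)}s_{x+1}^{(3)} .
\eeq
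We allow both signs of $\beta$. Rotating every second spin by $\pi$ about the third axis turns $H(\Delta)$ into $-H(-\Delta)$, so it is enough to treat $\Delta\ge1$.

The Hubbard chain has two fermion modes $c_x=(c_{x\up},c_{x\dn})$ per site, with $n_x=c_x^\dag c_x$ and $\vs_x=\frac12c_x^\dag\boldsymbol\sigma c_x$, where $\boldsymbol\sigma$ denotes the Pauli matrices. Its Hamiltonian density is
\beq\label{hubbard}
 h_x=-c_x^\dag c_{x+1}-c_{x+1}^\dag c_x+U(n_{x\up}-\tfrac12)(n_{x\dn}-\tfrac12)-\mu(n_x-1)-Bs_x .
\eeq
Half filling is $\mu=0$. The transformation $c_{x\dn}\mapsto(-1)^xc_{x\dn}^\dag$ sends $(U,\mu,B)$ to $(-U,B/2,2\mu)$, and the charge current to $2j_x$. The claim on the charge current thus follows from the claim on the spin current, and we set $B=0$ from now on. All operators that we use are even. They remain local under the Jordan--Wigner transformation, which turns (\ref{hubbard}) into a spin chain with four states per site.

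For a translation-invariant chain of finite range, the Gibbs states of finite intervals converge to a faithful state $\omega$, which is the unique KMS state. It inherits the symmetries of $H$. In particular $\omega(s_x)=\omega(j_x)=0$. We need three results of Araki \cite{Araki}; for the form of the second, see \cite[Section 3.2]{ORB}.
\begin{itemize}
\item[(G1)] If $A$ is supported in $(-\infty,x]$ and $A'$ in $[x+d,\infty)$, then
\[
 |\omega(AA')-\omega(A)\omega(A')|\le Ce^{-d/\xi}\|A\|\,\|A'\| .
\]
\item[(G2)] Let $\rho_W$ be the Gibbs state formed with the interaction terms contained in an interval $W$. For every $A\ge0$ supported in $W$,
\[
 C^{-1}\rho_W(A)\le\omega(A)\le C\rho_W(A),
\]
with $C$ independent of $W$.
\item[(G3)] For local $A$, the map $z\mapsto\tau_z(A)$ is entire. Moreover $\tau_z(A)$ is exponentially localised, uniformly for $z$ in compact sets.
\end{itemize}
Constants $C,c>0$ may depend on the model, on $\beta$ and on fixed exponents. They never depend on the time or on the length of a segment.

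\subsection{Transferred charges and time derivatives}

On exponentially localised operators, consider the positive semi-definite form
\[
 \bra A,A'\ket=\sum_x\big[\omega(A_x^\dag A')-\omega(A^\dag)\omega(A')\big],\qquad \ns A^2=\bra A,A\ket .
\]
Equivalently, $\ns A^2$ is the limit of $N^{-1}$ times the variance of $A_1+\dots+A_N$. The form is invariant under $\tau_t$. It identifies an operator with its translates, and we write $A\simeq A'$ when $\ns{A-A'}=0$. With this notation $\sigma(t)=\ns{Q_0(t)}$.

If $A$ is supported on $\ell$ consecutive sites, we use the Cauchy--Schwarz inequality for $|x|\le2\ell$ and (G1) beyond. This gives
\beq\label{crude}
 \sum_x\big|\omega(A_x^\dag A)-|\omega(A)|^2\big|\le C\ell\,\omega(A^\dag A)+Ce^{-c\ell}\|A\|^2 .
\eeq

\begin{propo}\label{ptrial}
For any two finitely-supported operators $A$ and $g$,
\[
 \Big\|\int_0^tdu\,\tau_u(A)\Big\|_\star\le2\ns g+t\,\ns{A-\dot g}.
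\]
\end{propo}
\proof The integral equals $\tau_t(g)-g+\int_0^tdu\,\tau_u(A-\dot g)$, and $\tau_u$ preserves the seminorm. \cqfd

We shall also use that the susceptibility is strictly positive,
\beq\label{chi}
 \chi=\bra s_0,s_0\ket>0 .
\eeq
A proof is given in Appendix \ref{appchi}.

\section{Quantum-group spin and the easy-axis chain}\label{seasy}

\subsection{Definitions and general comments}

Let $\Delta=(q+q^{-1})/2$ with $q>1$, and put $[n]=(q^n-q^{-n})/(q-q^{-1})$. Following Pasquier and Saleur \cite{PS}, we replace $h_x$ by
\[
 \hat h_x=h_x-\frac\Delta4-\frac{q-q^{-1}}4\,(s_x-s_{x+1})=-\frac12|v\ket\bra v|,\qquad
 v=q^{1/2}|\!\up\dn\ket-q^{-1/2}|\!\dn\up\ket .
\]
The added terms telescope, so the dynamics, the state $\omega$ and the current (\ref{current}) are unchanged. In this section $\rho_W$ is formed with the $\hat h_x$.

For an interval $W$, let $S_W=\sum_{x\in W}s_x$ and
\[
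 F_W=\sum_{x\in W}q^{-S_{W,<x}}\,s_x^-\,q^{S_{W,>x}},
\]
where $S_{W,<x}$ and $S_{W,>x}$ are the magnetisations of the parts of $W$ on either side of $x$. These operators satisfy $[F_W^\dag,F_W]=[2S_W]$ and generate a unitary representation of $U_q(sl_2)$. The Hilbert space of $W$ is therefore an orthogonal sum of multiplets. A multiplet of spin $J$ has an orthonormal basis $|J,m\ket$, $m=-J,\dots,J$, with $S_W=m$ and
\beq\label{lower}
 F_W|J,m\ket=\sqrt{[J+m][J-m+1]}\;|J,m-1\ket .
\eeq
We denote by $J_W$ the operator equal to $J$ on these multiplets, and we set $N_W=J_W-S_W$.

On two sites, both $F$ and $F^\dag$ annihilate $v$. It follows that every $\hat h_x$ contained in $W$ commutes with $F_W$, $F_W^\dag$ and $S_W$, hence with $J_W$. For $W=[1,\ell]$ and any function $f$ we obtain
\beq\label{ends}
 \dot g=i[\hat h_0,g]+i[\hat h_\ell,g],\qquad g=f(J_W,S_W).
\eeq

The following picture guides the construction, although the proof does not rely on it. Draw a spin configuration as a path with steps $\pm\frac12$. As $q\to\infty$, $J_W$ becomes the sum of the heights of the two ends of the path above its lowest point. This is the link between quantum groups and Pitman's theorem \cite{Biane,CC}. A current $j_0$ or $j_\ell$ lowers the corresponding end. Hence $\dot J_W$ should be $-j_0-j_\ell$, unless one end lies near the lowest point, which has probability of order $\ell^{-1/2}$.

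\subsection{Adding one site to a segment}

Let $W$ be obtained from an interval $W^\circ$ by adding one site on the right. Fix a multiplet of $W^\circ$, of spin $J$, and a value $M$ of $S_W$. This defines a block of dimension at most two, invariant under $N_W$ and $N_{W^\circ}$. Put $a=J+M+\frac12$ and $b=J-M+\frac12$.

\begin{propo}\label{pstep}
On this block, for every function $\phi$,
\[
 \|\phi(N_W)-\phi(N_{W^\circ})\|\le q^{-a}\,|\phi(b)-\phi(b-1)| .
\]
\end{propo}
\proof Suppose first that $a,b\ge1$. The block is spanned by $u_\up=|J,M-\frac12\ket\otimes|\!\up\ket$ and $u_\dn=|J,M+\frac12\ket\otimes|\!\dn\ket$. On these vectors $N_{W^\circ}$ equals $b$ and $b-1$ respectively. The block is also spanned by unit vectors $\psi_\pm$ with $J_W=J\pm\frac12$, on which $N_W$ equals $b$ and $b-1$. Thus
\[
 \phi(N_W)-\phi(N_{W^\circ})=\big(\phi(b)-\phi(b-1)\big)\big(|\psi_+\ket\bra\psi_+|-|u_\up\ket\bra u_\up|\big),
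\]
and the last factor has norm $|\bra u_\dn|\psi_+\ket|$.

By (\ref{lower}), the eigenvalues of $F_W^\dag F_W$ on $\psi_+$ and $\psi_-$ are $[a][b+1]$ and $[a-1][b]$. They differ by $[a+b]$. On the other hand $F_W=F_{W^\circ}q^{s}+q^{-S_{W^\circ}}s^-$, where $s$ and $s^-$ act on the new site, so that $\|F_Wu_\dn\|^2=q^{-1}[a][b]$. Comparing the two descriptions,
\[
 |\bra u_\dn|\psi_+\ket|^2=\frac{q^{-1}[a][b]-[a-1][b]}{[a+b]}=\frac{q^{-a}[b]}{[a+b]}\le q^{-2a},
\]
because $[a+b]=q^a[b]+q^{-b}[a]$.

In the remaining cases the block is one-dimensional. If $b=0$, then $N_W=N_{W^\circ}=0$. If $a=0$, then $N_W=b$ and $N_{W^\circ}=b-1$. The bound holds in both cases. \cqfd

\subsection{Statistics of the spin of a segment}

\begin{propo}\label{pstat}
Let $W$ have $\ell\ge3$ sites and let $w\ge\log^2\ell$. Let $\Pi$ be the spectral projector on $J_W-|S_W|\le4w$. Then
\[
 \omega(J_W^2)\le C\ell,\qquad \omega(\Pi)\le C\,\frac{w\log\ell}{\sqrt\ell}.
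\]
\end{propo}
\proof The density matrix of $\rho_W$ commutes with the quantum group. In the state $\rho_W$, and given $J_W=J$, the magnetisation $S_W$ is therefore uniformly distributed over its $2J+1$ values. Hence $\rho_W(J_W^2)\le3\rho_W(S_W^2)$. Using (G2) twice and then (G1), we get $\omega(J_W^2)\le C\omega(S_W^2)\le C\ell$.

At most $10w$ of the $2J+1$ values satisfy $J-|m|\le4w$, and $J_W\ge|S_W|$. The same argument thus gives
\beq\label{pi}
 \omega(\Pi)\le C\,\omega\big(\min(1,5w/|S_W|)\big).
\eeq
In the state $\omega$, the commuting operators $s_x$ form a bounded stationary random sequence. By (G1) its strong mixing coefficients decay exponentially, and by (\ref{chi}) its limiting variance is positive. For such a sequence, Tikhomirov's theorem \cite{Tikh} states that the distribution function of the normalised sum of $\ell$ terms is uniformly within $C\ell^{-1/2}\log^2\ell$ of the Gaussian one. Consequently $|S_W|\le k$ has probability at most $Ck/\sqrt\ell$ for every $k\ge w$. Splitting (\ref{pi}) into $O(\log\ell)$ dyadic ranges of $|S_W|$ proves the claim. \cqfd

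\subsection{The regularised spin and its time derivative}

We now modify $J_W$ in the rare situation where $J_W-|S_W|$ is small. Fix $0<\delta<1/8$, take $\ell$ large, and set
\[
 W=[1,\ell],\qquad r=\lceil\ell^\delta\rceil,\qquad w=r^2 .
\]
Choose a smooth real function $\varphi$ which is constant on $(-\infty,1]$ and satisfies $\varphi(y)=y$ for $y\ge2$. For $(J,S)\in{\mathbb R}^2$, define
\[
 f(J,S)=\alpha(S)+w\,\varphi\Big(\frac{J-\alpha(S)}w\Big),\qquad \alpha(S)=\sqrt{w^2+S^2}.
\]
Since $|S|\le\alpha(S)\le|S|+w$, this function has the following properties:
\begin{itemize}
\item[(i)] $f=J$ where $J-|S|\ge3w$;
\item[(ii)] $f$ depends only on $S$ where $J-|S|\le w$;
\item[(iii)] its derivatives of order $n\ge1$ are bounded by $C_nw^{1-n}$.
\end{itemize}
Let $g=f(J_W,S_W)$. As $|f|\le C(J+w)$ for $J\ge|S|$, Proposition \ref{pstat} and (\ref{crude}) give
\beq\label{gsize}
 \omega(g^2)\le C\ell,\qquad \ns g\le C\ell .
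\eeq

\begin{propo}\label{pder}
We have $\dot g=-j_0-j_\ell+e$, where $e$ is Hermitian and, for every $N\ge1$,
\beq\label{ebound}
 \omega\big((e_1+\dots+e_N)^2\big)\le CN\ell^{-1/2+4\delta}.
\eeq
\end{propo}
\proof We treat the term $i[\hat h_\ell,g]$ of (\ref{ends}), and obtain the other by symmetry at the end. Call an operator real if it is real in the basis that diagonalises the $s_x$. The finite-volume density matrices are real, and so are $\hat h_x$, $J_W$ and $S_W$. Hence
\beq\label{real}
 \omega\big(i[A,A']\big)=0\qquad\mbox{for real Hermitian local $A$ and $A'$}.
\eeq

\medskip\noindent $\bullet$ {\bf Detaching the last $r$ sites.}
For $0\le k\le r$, let $W_k=[1,\ell-k]$ and $M_k=S_W-S_{W_k}$, so that $|M_k|\le k/2$. Define
\[
 g^{[k]}=f(J_{W_k}+M_k,\,S_{W_k}+M_k)=f(N_{W_k}+S_W,\,S_W).
\]
Then $g^{[0]}=g$. To compare $g^{[k]}$ with $g^{[k+1]}$, fix the values of the last $k$ spins and a block of Proposition \ref{pstep} for the pair $W_{k+1}\subset W_k$. There $S_W$ and $M_k$ are numbers, and we take $\phi(n)=f(n+S_W,S_W)$.

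By (iii), $|\phi(b)-\phi(b-1)|\le C$. By (ii), this difference vanishes unless $b+S_W-|S_W|>w$. In that case
\[
 a=b+2S_W-2M_k>w-r .
\]
Therefore $\|g-g^{[r]}\|\le Cr\,q^{r-w}$, which decays faster than any power of $\ell$.

Put $u(J,S)=f(J,S)-J$. The operators $J_{W_r}$ and $S_{W_r}$ commute with $\hat h_\ell$, and $i[\hat h_\ell,M_r]=-j_\ell$. We thus have
\[
 i[\hat h_\ell,g]=-j_\ell+R+R',
\]
with
\[
 R=i\big[\hat h_\ell,\,u(J_{W_r}+M_r,S_{W_r}+M_r)\big],\qquad R'=i[\hat h_\ell,g-g^{[r]}].
\]
Both operators are Hermitian and supported in $[1,\ell+1]$. Both have zero mean by (\ref{real}).

\medskip\noindent $\bullet$ {\bf The remainder is rarely non-zero.}
The operator $M_r-s_\ell$ commutes with $\hat h_\ell$, and $u$ has bounded gradient. Hence $\|R\|\le C$. By (i), $R=R\Pi=\Pi R$, where $\Pi$ projects on $J_{W_r}-|S_{W_r}|\le4w$. Proposition \ref{pstat} gives
\beq\label{Rsq}
 \omega(R^2)\le C\,w\,\ell^{-1/2}\log\ell .
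\eeq

\medskip\noindent $\bullet$ {\bf The remainder is uncorrelated with what lies to its left.}
We claim that for every $A$ supported in $(-\infty,\ell-r]$,
\beq\label{mart}
 |\omega(AR)|\le C\ell^{-3}\|A\| .
\eeq
Expand $u(J_{W_r}+M_r,S_{W_r}+M_r)$ in powers of $M_r$, up to order $n-1$. By (iii), the error has norm at most $C_nw^{1-n}r^n=C_nr^{2-n}$. We fix $n$, depending only on $\delta$, so that this is $O(\ell^{-3})$.

The term of order zero commutes with $\hat h_\ell$. The term of order $m\ge1$ is $u_mM_r^m$, where $u_m$ is supported in $W_r$ and $\|u_m\|\le C$. Write $M_r^m$ as a sum of $r^m$ monomials $s_{x_1}\cdots s_{x_m}$, with $\ell-r<x_i\le\ell$. Among the points $\ell-r,x_1,\dots,x_m,\ell$, two consecutive ones are at distance at least $r/n$. Split the monomial at this gap into a left factor $Z$ and a right factor $Z'$. By (G1), its contribution to $\omega(AR)$ is
\[
 \omega\big(Au_mZ\;i[\hat h_\ell,Z']\big)=\omega(Au_mZ)\,\omega\big(i[\hat h_\ell,Z']\big)+O\big(e^{-r/(n\xi)}\|A\|\big).
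\]
The product on the right vanishes by (\ref{real}). Summing over the monomials proves (\ref{mart}).

\medskip\noindent $\bullet$ {\bf Summation.}
The quantity $|\omega(R_xR)|$ is even in $x$. For $|x|\le r$ we bound it by (\ref{Rsq}). For $-3\ell\le x<-r$ we use (\ref{mart}) with $A=R_x$, and for $|x|>3\ell$ we use (G1). This yields
\[
 \sum_x|\omega(R_xR)|\le C\,r\,w\,\ell^{-1/2}\log\ell+C\ell^{-2}\le C\ell^{-1/2+4\delta}.
\]
By (\ref{crude}), the same sum for $R'$ is smaller than any power of $\ell^{-1}$. Hence $R+R'$ satisfies (\ref{ebound}).

Finally, let $\Theta$ be the reflection $x\mapsto\ell+1-x$ combined with the rotation of all spins by $\pi$ about the first axis. It preserves $\omega$, exchanges $F_W$ with $F_W^\dag$, and reverses $S_W$. It therefore preserves $J_W$ and, $f$ being even in $S$, it preserves $g$. It sends $\hat h_\ell$ to $\hat h_0$ and $j_\ell$ to $j_0$. Thus $i[\hat h_0,g]=-j_0+\Theta(R+R')$, and $e=R+R'+\Theta(R+R')$ has the stated properties. \cqfd

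\subsection{Bound on the transferred charge}

\begin{propo}\label{peasy}
For the XXZ chain in zero field with $|\Delta|>1$, the bounds (\ref{main1}) hold for every real $\beta$ and every $\epsilon>0$. In particular ${\sf D}=0$.
\end{propo}
\proof It suffices to consider large $t$. We choose $\ell=\lceil t^{4/5}\rceil$ and $\delta<\min(1/8,\epsilon/4)$. By Proposition \ref{pder}, $\dot g\simeq-2j_0+e$ with $\ns e\le C\ell^{-1/4+2\delta}$. Proposition \ref{ptrial} and (\ref{gsize}) give
\[
 \sigma(t)\le C\ell+Ct\,\ell^{-1/4+2\delta}\le Ct^{4/5+2\delta},
\]
which is the first bound.

For the second, write $\|A\|_2^2=\omega(A^\dag A)$. Translating and integrating the identity of Proposition \ref{pder},
\[
 Q_x(t)+Q_{x+\ell}(t)=g_x-\tau_t(g_x)+\int_0^tdu\,\tau_u(e_x).
\]
Charge conservation gives $Q_0(t)-Q_x(t)=\tau_t(S_{[1,x]})-S_{[1,x]}$. For $1\le x\le2\ell$, this has $\|\cdot\|_2$ at most $C\sqrt\ell$. We average the previous identity over $x=1,\dots,\ell$, and use (\ref{gsize}) and (\ref{ebound}) with $N=\ell$. The result is
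\[
 \|Q_0(t)\|_2\le C\sqrt\ell+Ct\,\ell^{-3/4+2\delta}\le Ct^{2/5+2\delta}.
\]
\cqfd

\section{Flat currents: the isotropic and Hubbard chains}\label{sflat}

\subsection{Definitions and general comments}

At $q=1$, Proposition \ref{pstep} provides no decay and a different charge is needed. In this section $h_x$ commutes with the three components of $\vs_x+\vs_{x+1}$, and the current is the vector $\vj_x=i[h_x,\vs_{x+1}]$. The state $\omega$ is rotation invariant. Hence $\vs$ and $\vj$ have zero mean, and
\beq\label{offdiag}
 \omega\big(s_x^{(a)}s_y^{(b)}\big)=0\qquad(a\ne b).
\eeq
In both models, space reflection preserves $\omega$ and $\vs$ and reverses $\vj$, so that
\beq\label{orth}
 \bra s_0^{(a)},j_0^{(b)}\ket=0\qquad\mbox{for all }a,b .
\eeq

We say that the current is {\em flat} if there are local vector operators $\va$ and $\vp$ such that
\beq\label{flat}
 \vk_x:=i[h_x,\vs_x\times\vs_{x+1}]=\dot\va_x+\vp_x-\vp_{x+1}.
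\eeq
This is the lattice form of the zero-curvature condition behind non-local charges \cite{Luscher,Bernard}. Subtracting constants, we may assume that $\va$ and $\vp$ have zero mean.

For the isotropic chain, $h_x=\frac12P-\frac14$, where $P$ exchanges the two spins. One finds $\vj_x=\vs_x\times\vs_{x+1}=\frac i2P(\vs_{x+1}-\vs_x)$. This operator anticommutes with $P$, so $\vk_x=iP\vj_x=\frac12(\vs_x-\vs_{x+1})$. Thus (\ref{flat}) holds with $\va=0$ and $\vp=\vs/2$.

For the Hubbard chain, (\ref{flat}) holds with $\va=-\vj/U$. This expresses the Yangian symmetry found by Uglov and Korepin \cite{UK}, and we verify it in Appendix \ref{apphub}. Apart from (\ref{orth}) and (\ref{flat}), nothing specific to the two models is used below.

\subsection{A cubic operator and its time derivative}

Write $\vS=\sum_{x=1}^\ell\vs_x$, $\vS'=\vS-\vs_1$ and $\vS''=\vS-\vs_\ell$. The Yangian charge of the segment $[1,\ell]$ is
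\[
 \vY=\sum_{1\le x<y\le\ell}\vs_x\times\vs_y-\sum_{x=1}^{\ell-1}\va_x .
\]
In the double sum, an interior term $h_x$ commutes with everything except $\vs_x\times\vs_{x+1}$. By (\ref{flat}) the interior contributions to $\dot\vY$ telescope, leaving
\beq\label{Ydot}
 \dot\vY=\vj_0\times\vS'-\vS''\times\vj_\ell+\vp_1-\vp_\ell,\qquad \dot\vS=\vj_0-\vj_\ell .
\eeq
The two currents enter $\dot\vY$ with the same sign, but they are multiplied by the total spin, whose mean vanishes. We therefore multiply by the total spin once more, and define
\[
 g^{[\ell]}=\ell^{-1}\,Y^{(2)}S^{(3)} .
\]
Its norm is at most $C\ell^2$, so (\ref{crude}) gives $\ns{g^{[\ell]}}\le C\ell^{5/2}$.

\begin{propo}\label{pcubic}
There are vectors $\boldsymbol\lambda_\ell\in{\mathbb C}^3$ and local operators $Z^{[\ell]}$ and $E^{[\ell]}$ such that
\[
 \dot g^{[\ell]}\simeq-2\chi\,j_0^{(1)}+\boldsymbol\lambda_\ell\cdot\vs_0+Z^{[\ell]}+E^{[\ell]},
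\]
where $\ns{E^{[\ell]}}\le C\ell^{-1/2}$ and $|\bra Z^{[\ell]},Z^{[\ell']}\ket|\le C\ell/\ell'$ for $2\le\ell\le\ell'$.
\end{propo}
\proof From (\ref{Ydot}),
\begin{align*}
 \ell\,\dot g^{[\ell]}={}&\big(j_0^{(3)}S'^{(1)}-j_0^{(1)}S'^{(3)}\big)S^{(3)}
 -\big(S''^{(3)}j_\ell^{(1)}-S''^{(1)}j_\ell^{(3)}\big)S^{(3)}\\
 &+\big(p_1^{(2)}-p_\ell^{(2)}\big)S^{(3)}+Y^{(2)}\big(j_0^{(3)}-j_\ell^{(3)}\big).
\end{align*}
The terms containing $\vp$ or $\va$ are quadratic. Each is a centred local operator at one end of the segment, multiplied by a sum over the segment of centred local operators. After division by $\ell$, their seminorm is $O(\ell^{-1/2})$ by Proposition \ref{pwick}. We put them in $E^{[\ell]}$.

All other terms are cubic. They are sums over $y,y'\in[1,\ell]$, with coefficients $0$ or $\pm1$, of products of one end current and two spin components at $y$ and $y'$. In each product of three centred operators we write
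\beq\label{wick}
 ABD=\;:\!ABD\!:+\;\omega(AB)D+\omega(AD)B+\omega(BD)A .
\eeq
Let $Z^{[\ell]}$ be $\ell^{-1}$ times the sum of the Wick-ordered parts $:\!ABD\!:$. The bound on $\bra Z^{[\ell]},Z^{[\ell']}\ket$ is Proposition \ref{pwick}.

Contracting the current with one spin leaves the other spin. Up to translations, these terms add up to $\boldsymbol\lambda_\ell\cdot\vs_0$ for some $\boldsymbol\lambda_\ell$. Contracting the two spins leaves the current. By (\ref{offdiag}), only two such contractions survive, and they give
\[
 -\ell^{-1}\Big[\omega\big(S'^{(3)}S^{(3)}\big)+\omega\big(S''^{(3)}S^{(3)}\big)\Big]j_0^{(1)}
 =\big(-2\chi+O(\ell^{-1})\big)j_0^{(1)} .
\]
The last error is also put in $E^{[\ell]}$. \cqfd

\subsection{Averaging over scales}

The remainder $Z^{[\ell]}$ is bounded but not small. However, remainders belonging to different scales are almost orthogonal, and their average is small. This leads to the following result.

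\begin{propo}\label{pflat}
For an $SU(2)$-invariant chain satisfying (\ref{orth}) and (\ref{flat}), the spin current obeys (\ref{main2}) for every real $\beta$. This applies to the XXZ chain with $|\Delta|=1$ and to the Hubbard chain with $U\ne0$ and $B=0$. The same bound holds for the charge current of the Hubbard chain with $U\ne0$ and $\mu=0$. In each case ${\sf D}=0$.
\end{propo}
\proof Let $\bar g$ be the average of $g^{[\ell]}$ over $\ell=2,4,\dots,2^n$. By Proposition \ref{pcubic},
\[
 \dot{\bar g}\simeq A+\bar e,\qquad A=-2\chi\,j_0^{(1)}+\boldsymbol\lambda\cdot\vs_0,
\]
for some $\boldsymbol\lambda$, with
\[
 \ns{\bar e}^2\le\frac C{n^2}\sum_{k,k'=1}^n2^{-|k-k'|}+\frac C{n^2}\le\frac Cn .
\]
The continuity equation gives $\tau_u(\vs_0)\simeq\vs_0$. By (\ref{orth}), the spin is then orthogonal to $\tau_u(j_0^{(1)})$ for all $u$. Using rotation invariance to pass from $j^{(1)}$ to $j^{(3)}$, and then Proposition \ref{ptrial}, we find
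\[
 2\chi\,\sigma(t)\le\Big\|\int_0^tdu\,\tau_u(A)\Big\|_\star\le C\,2^{5n/2}+\frac{Ct}{\sqrt n}.
\]
For large $t$ take $n=\lfloor\frac15\log_2t\rfloor$. Since $\chi>0$, this is (\ref{main2}). The cases $\Delta=-1$ and of the Hubbard charge current follow from the transformations of Section \ref{smodel}. \cqfd

\section{Conclusion}

We have shown that the XXZ chain with $|\Delta|\ge1$ in zero field, and the Hubbard chain in zero field or at half filling, have no ballistic transport of the corresponding charge at any non-zero temperature. No classification of conserved quantities was needed. Since the current is a limit of time derivatives, it is orthogonal to all of them at once.

We have not obtained the expected laws $\sigma^2\propto t$ and $\sigma^2\propto t^{4/3}$. In the easy-axis case we used only one of the two $U_q(sl_2)$ symmetries, the one that follows the lowest point of the magnetisation path. A finite diffusion constant would probably require following the whole ordered sequence of large minima and maxima. In the isotropic case we used only a cubic polynomial in the spins. It is natural to expect that operators of higher degree turn the logarithm into a power.

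\appendix

\section{Positivity of the susceptibility}\label{appchi}

Let $b=s_0^+$ and $S=S_{[-N,N]}$. The KMS condition, together with $Sb^\dag=b^\dag(S-1)$, gives
\[
 \omega\big(b^\dag\tau_{i\beta}(b)\,\tau_{i\beta}(S)\big)=\omega(bSb^\dag)=\omega(bb^\dag S)-\omega(bb^\dag).
\]
The charge transferred in imaginary time is again localised at the ends:
\[
 \tau_{i\beta}(S)-S=i\int_0^\beta du\,\tau_{iu}(j_{-N-1}-j_N).
\]
This operator has zero mean. By (G1) and (G3), its contribution to the left-hand side above tends to zero as $N\to\infty$. The exponentially localised operator $X=b^\dag\tau_{i\beta}(b)-bb^\dag$ therefore satisfies
\[
 \bra X^\dag,s_0\ket=\lim_{N\to\infty}\omega(XS)=-\omega(bb^\dag).
\]
The right-hand side is non-zero because $\omega$ is faithful. By the Cauchy--Schwarz inequality $\ns{s_0}>0$, which is (\ref{chi}).

\section{Flatness of the Hubbard current}\label{apphub}

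Put $\vb_{xy}=\frac12c_x^\dag\boldsymbol\sigma c_y$ and consider the bond $(1,2)$. The on-site terms of (\ref{hubbard}) commute with the spins when $B=0$, and
\[
 \vj_1=-i(\vb_{12}-\vb_{21}),\qquad \vk_1=\vs_1\times\vj_1-\vj_1\times\vs_2 .
\]

We first note that $\vs_1\times\vb_{12}=i\vb_{12}(1-n_1)$. If site $1$ is empty, this is the identity $\boldsymbol\sigma\times\boldsymbol\sigma=2i\boldsymbol\sigma$. If it is singly occupied, $\vb_{12}$ fills it and $\vs_1$ then gives zero. If it is full, $\vb_{12}$ gives zero. Next, the commutation relations give $\vs_1\times\vb_{21}+\vb_{21}\times\vs_1=i\vb_{21}$. Taking adjoints and exchanging the two sites, we obtain
\[
 \vs_1\times\vb_{21}=in_1\vb_{21},\qquad \vb_{12}\times\vs_2=i(1-n_2)\vb_{12},\qquad \vb_{21}\times\vs_2=i\vb_{21}n_2 .
\]
Hence
\[
 \vk_1=n_2\vb_{12}-\vb_{12}n_1+\vb_{21}n_2-n_1\vb_{21}.
\]

With $d_x=n_{x\up}n_{x\dn}$, one has $[d_1+d_2,\vb_{12}]=\vb_{12}n_1-n_2\vb_{12}$, and likewise with the sites exchanged. It follows that $\vk_1=-i[d_1+d_2,\vj_1]$.

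Finally, let $T$ be the total hopping term. A one-particle computation gives
\[
 i[T,\vj_1]=\tilde\vp_1-\tilde\vp_2,\qquad \tilde\vp_x=2\vs_x-\vb_{x-1,x+1}-\vb_{x+1,x-1}.
\]
The remaining part of $H$ is a multiple of the particle number, up to a constant, and commutes with $\vj_1$. Altogether $i[H,\vj_1]=\tilde\vp_1-\tilde\vp_2-U\vk_1$. This is (\ref{flat}) with $\va=-\vj/U$ and $\vp=\tilde\vp/U$.

\section{Sums of truncated correlations}\label{appwick}

Fix a finite family of centred local operators. A {\em quadratic sum} at scale $\ell$ is $\ell^{-1}\sum_yK(y)A_{x}B_y$. A {\em cubic sum} is $\ell^{-1}\sum_{y,y'}K(y,y'):\!A_xB_yD_{y'}\!:$, with the Wick ordering (\ref{wick}). Here $A,B,D$ belong to the family, $x$ is a fixed site, $y$ and $y'$ run over $[1,\ell]$, and $|K|\le1$. The factors may appear in any fixed order.

\begin{propo}\label{pwick}
A quadratic sum $E$ satisfies $\ns E^2\le C/\ell$. Two cubic sums $Z$ and $Z'$, at scales $\ell\le\ell'$, satisfy $|\bra Z,Z'\ket|\le C\ell/\ell'$.
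\end{propo}
\proof Expand the expectation of an ordered product as a sum over partitions of products of truncated correlations, keeping the order inside each block. Apply (G1) across the largest gap between the points of a block. This bounds a truncated correlation of at most six operators by $Ce^{-cd}$, where $d$ is the diameter of the set of points. It is therefore absolutely summable over all its points but one.

Consider the covariance of two Wick-ordered triples. Blocks of size one vanish, because the operators are centred. The Wick ordering removes exactly the partitions containing a pair internal to one triple. Subtracting the product of the means removes the partition into the two triples. In every remaining partition, each block meets both triples, so there are at most three blocks.

In $\bra Z,Z'\ket$ we sum over the translations of $Z'$ relative to $Z$. For an upper bound, we let the three points of the second triple range freely over ${\mathbb Z}$. In each block, select one point of the first triple, taking the fixed site $x$ in the block that contains it. Summing over all unselected points gives a constant. At most two selected points remain, each with $\ell$ possible values. The total is at most $C\ell^2/(\ell\ell')$.

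For two quadratic sums the same argument leaves at most one free point, and gives $C\ell/\ell^2$. \cqfd

\end{document}
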